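\documentclass[10pt]{article}
\usepackage[totalwidth=450pt,totalheight=640pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{THE}{Theorem}
\newtheorem{LEM}{Lemma}
\newtheorem{PRO}{Proposition}
\newtheorem{DEF}{Definition}

\newcommand{\ham}{\mathrm{ham}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\sm}{\setminus}
\newcommand{\defproblem}[3]{\smallskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textsc{#1}\\ \textbf{Input:} #2\\ \textbf{Question:} #3\end{minipage}}\smallskip}

\title{Hamiltonian Cycles and Path Partitions in AT-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Hamiltonian Cycle} and \textsc{Hamiltonian Path} are solvable in polynomial time on cographs, interval graphs and cocomparability graphs. None of these graphs contains an asteroidal triple (AT). Whether the two problems remain tractable on all AT-free graphs has been open since the 1990s.

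We show that they do, and that a minimum partition into paths can also be found in polynomial time. As Gajarsk\'y, Lampis and Ordyniak do for modular-width, we decide Hamiltonicity by a system of degree and connectivity constraints. We prove that on AT-free graphs such a system may be solved over the reals. This rests on a structural theorem: an AT-free graph on at least three vertices is Hamiltonian if and only if it is $1$-tough.
\end{abstract}

\section{Introduction}

This paper concerns graph classes in which the existence of a Hamiltonian cycle is decided by counting. Deleting $k\ge1$ vertices from a Hamiltonian graph leaves at most $k$ components. Connected graphs with this property are called $1$-tough~\cite{Chv73}. The property is far from sufficient in general, but it becomes sufficient in several classes with a linear structure.

The classical examples are cographs~\cite{Jung78}, interval graphs~\cite{Keil85} and their common generalization, cocomparability graphs. On cocomparability graphs, polynomial-time algorithms were given by Damaschke, Deogun, Kratsch and Steiner~\cite{DDKS91} for \textsc{Hamiltonian Path} and by Deogun and Steiner~\cite{DS94} for \textsc{Hamiltonian Cycle}. Deogun, Kratsch and Steiner~\cite{DKS97} then proved that $1$-tough cocomparability graphs are Hamiltonian. These three results work with a partial order whose incomparable pairs are the edges of the graph.

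Corneil, Olariu and Stewart~\cite{COS97} proposed the absence of asteroidal triples as the common source of linearity in these classes. AT-free graphs form a much larger class, which includes the complements of all triangle-free graphs, and they need not come from any partial order. Some problems, such as \textsc{Independent Set}, remain tractable on them, while others, such as \textsc{Clique}, become NP-complete~\cite{BKKM99}. On which side are \textsc{Hamiltonian Cycle} and \textsc{Hamiltonian Path}? The question dates from the 1990s (see~\cite{BKKM99}) and, to our knowledge, has not been answered. Algorithms are known for claw-free AT-free graphs~\cite{BDK00}. The recent theorems that $2$-tough chordal graphs~\cite{Chordal26} and $2$-tough $2K_2$-free graphs~\cite{FanLiu26} are Hamiltonian concern classes incomparable with ours.

Our main contribution is to answer this question. We prove that every $1$-tough AT-free graph on at least three vertices is Hamiltonian, and we give a min-max formula for the least number of paths that partition an AT-free graph (Theorem~\ref{the:tough}). From this we obtain polynomial-time algorithms that find a Hamiltonian cycle, if there is one, and a minimum partition into paths (Theorem~\ref{the:alg}).

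Our decision procedure has a parallel in the work of Gajarsk\'y, Lampis and Ordyniak on modular-width~\cite{GLO13}. They describe a subgraph only by the numbers of paths into which it can be partitioned, and they show that any integer solution to a system of degree and connectivity constraints can be realized by a Hamiltonian cycle. Their integer program is tractable because it has few variables. We write constraints of the same kind for an AT-free graph of any size, and show that a \emph{fractional} solution already guarantees a cycle. The two methods can be used in one dynamic program. This extends their fixed-parameter algorithm to a parameter that is never larger than modular-width and is zero on all AT-free graphs (Theorem~\ref{the:mw}).

The structural proof builds the cycle one vertex at a time, always continuing at an extreme vertex of the remaining graph. This much is familiar from interval graphs~\cite{Keil85} and from the spine theorem of~\cite{COS97}, and our extreme vertices are the admissible vertices of~\cite{COS99}. The difficulty is that the counting conditions may forbid every admissible continuation. We overcome it by first \emph{adding} edges. If a counting condition holds with equality for a set $X$, then no solution uses an edge inside $X$, so any minimal separator inside $X$ can be made a clique at no cost. This creates no asteroidal triple, an idea familiar from M\"ohring's work on minimal triangulations~\cite{Moh96}. Once all these separators are cliques, a valid continuation always exists.

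\section{Preliminaries}

Graphs are finite and simple. For a graph $H$ and $X\subseteq V(H)$, we write $H[X]$ for the induced subgraph and $H\sm X$ for $H[V(H)\sm X]$. The set $N(X)$ consists of the vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. We identify components with their vertex sets and denote their number by $c(H)$. An \emph{$A$--$B$ path} has its first vertex in $A$ and its last vertex in $B$. Its other vertices are unrestricted, and it may consist of a single vertex. For a statement $\varphi$, the value $[\varphi]$ is $1$ if $\varphi$ holds and $0$ otherwise.

\subsection{Considered Problems}

As in~\cite{GLO13}, $\ham(G)$ denotes the minimum number of vertex-disjoint paths that together contain all vertices of $G$.

\defproblem{Partitioning Into Paths}{A graph $G$.}{What is $\ham(G)$?}

\defproblem{Hamiltonian Path (Hamiltonian Cycle)}{A graph $G$.}{Is there a path (a cycle) through all vertices of $G$?}

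\subsection{Toughness and Separators}

For $X\subseteq V(H)$ let
\[ \sigma_H(X)=c(H\sm X)-|X|. \]
We omit the subscript when the graph is $H$. A graph is \emph{$1$-tough} if it is connected and $\sigma(X)\le0$ for every nonempty $X$.

A set $K$ \emph{separates} two vertices if they lie in different components of $H\sm K$. A component $C$ of $H\sm K$ is \emph{full} if $N(C)=K$, and $K$ is a \emph{minimal separator} if it has at least two full components. An inclusion-minimal set separating $y$ and $z$ is a minimal separator, since the components of $y$ and $z$ are both full. We write $H_K$ for the graph obtained from $H$ by adding all missing edges inside $K$.

\subsection{Asteroidal Triples}

A path \emph{misses} a vertex $w$ if it contains no vertex of $N[w]$. Three vertices form an \emph{asteroidal triple} if any two of them are joined by a path that misses the third. A graph without such a triple is \emph{AT-free}. Induced subgraphs of AT-free graphs are AT-free. Adding a vertex adjacent to all others also preserves the property, because the new vertex lies on no path that misses a vertex.

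\subsection{Modular-Width}

Let $Q$ be a graph with vertices $v_1,\dots,v_k$, where $k\ge2$. The \emph{substitution} $Q(G_1,\dots,G_k)$ is the disjoint union of the nonempty graphs $G_1,\dots,G_k$, together with all edges between $G_i$ and $G_j$ for every edge $v_iv_j$ of $Q$. The modular decomposition builds a graph from single vertices by substitutions whose \emph{quotient graphs} $Q$ are complete, edgeless or prime. It can be computed in linear time~\cite{TCHP08}. The \emph{modular-width} is the largest order of a prime quotient graph. The \emph{record} of a graph $G$ is the pair $(\ham(G),|V(G)|)$.

\begin{PRO}[{\cite[Section 5.2]{GLO13}}]\label{pro:glo}
Let $H=Q(G_1,\dots,G_k)$. The record of $H$, and whether $H$ is Hamiltonian, depend only on $Q$ and the records of $G_1,\dots,G_k$. Both can be determined from these data in time $f(k)\,|V(H)|^{O(1)}$ for a computable function $f$.
\end{PRO}

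\subsection{Linear Programming}

\begin{PRO}[\cite{GLS88}]\label{pro:lp}
Consider a system of linear inequalities in $N$ variables, each inequality having encoding length at most $L$. Suppose that, for a given rational point, we can find a violated inequality or certify that there is none in polynomial time. Then we can decide in time polynomial in $N$ and $L$ whether the system has a real solution.
\end{PRO}

Propositions~\ref{pro:glo} and~\ref{pro:lp} are used only in Section~\ref{sec:alg}.

\section{End Sets in AT-Free Graphs}

In this section we describe the sets in which our paths will be required to start and finish. Informally, these are the sets from which the graph does not extend in two different directions.

\begin{DEF}
Let $A\subseteq V(H)$. For a vertex $w$, let $R_A(w)$ be the set of vertices that can be reached from $A$ by a path missing $w$. A \emph{fork} of $A$ is a pair of vertices $p,q\notin A$ with $p\in R_A(q)$ and $q\in R_A(p)$. A set without forks is an \emph{end set}. A vertex $u$ is \emph{admissible} if $\{u\}$ is an end set.
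\end{DEF}

Note that $R_A(w)$ is the union of the components of $H\sm N[w]$ that meet $A$. The set $V(H)$ is always an end set.

\begin{PRO}\label{pro:end}
If $A$ is an end set of $H$ and $Z\subseteq V(H)$, then $A\cap Z$ is an end set of $H[Z]$. If $u$ is admissible in $H$, then $N(u)$ is an end set of $H\sm\{u\}$.
\end{PRO}
\begin{proof}
A fork of $A\cap Z$ in $H[Z]$ is a fork of $A$ in $H$. If $p,q$ is a fork of $N(u)$ in $H\sm\{u\}$, then $u$ is adjacent to neither $p$ nor $q$. Prefixing $u$ to the two paths shows that $p,q$ is a fork of $\{u\}$.
\end{proof}

\begin{LEM}\label{lem:fill}
Let $K$ be a minimal separator of $H$. Every asteroidal triple of $H_K$ is an asteroidal triple of $H$, and every fork of a set $A$ in $H_K$ is a fork of $A$ in $H$.
\end{LEM}
\begin{proof}
Let $P$ be a path that misses a vertex $w$ in $H_K$. It suffices to join the ends of $P$ by a walk that misses $w$ in $H$. If $w\in K$, then $P$ avoids $K$ and is itself a path of $H$. Otherwise some full component $C$ of $K$ does not contain $w$, and so $C\cap N[w]=\emptyset$. Replace each new edge of $P$ by a path with interior in $C$.
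\end{proof}

The next lemma selects the vertex at which a path will continue. Its special case that every nonempty AT-free graph has an admissible vertex is known~\cite{COS99}.

\begin{LEM}\label{lem:select}
Let $A$ be a nonempty end set of an AT-free graph $H$. In polynomial time we can find a vertex $u\in A$ such that
\begin{enumerate}
\item[(a)] $u$ is admissible, and
\item[(b)] every clique that separates two neighbors of $u$ contains $A$.
\end{enumerate}
\end{LEM}
\begin{proof}
We use induction on $|V(H)|$. If every vertex of $A$ is adjacent to all other vertices of $H$, then any $u\in A$ satisfies (a) and (b). Assume that this is not the case. We first find a vertex $w$ such that
\begin{equation}\label{eq:w}
A\not\subseteq N[w],\qquad\text{and}\qquad w\in R_A(p)\ \text{ implies }\ p\in A .
\end{equation}
If $R_A(p)=\emptyset$ for all $p\notin A$, any $w$ with $A\not\subseteq N[w]$ will do. Otherwise choose $w\notin A$ with $|R_A(w)|$ maximum. Then $R_A(w)\neq\emptyset$, so $A\not\subseteq N[w]$. Suppose that $w\in R_A(p)$ for some $p\notin A$. Then $p\notin N[w]$, and $p\notin R_A(w)$ because $A$ has no fork. Hence $p$ lies in a component of $H\sm N[w]$ outside $R_A(w)$, so it has no neighbor in $R_A(w)$. This gives $R_A(w)\cup\{w\}\subseteq R_A(p)$, contrary to the choice of $w$. Thus~\eqref{eq:w} holds.

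For $x\notin N[w]$, let $C(x)$ be the component of $H\sm N[x]$ that contains $w$. Let $C$ be a largest set among the $C(x)$ with $x\in A\sm N[w]$, and put $Z=V(H)\sm N[C]$. Then $A\cap Z\ne\emptyset$ and $w\notin Z$. Let $u\in A\cap Z$ be the vertex given by induction for the end set $A\cap Z$ of $H[Z]$. As there is only one recursive call, $u$ is found in polynomial time.

Every $x\in A\cap Z$ satisfies $C\subseteq C(x)$, hence $C=C(x)$, and hence $N(C)\subseteq N(x)$. In particular $N(C)\subseteq N(u)$. We also have
\begin{equation}\label{eq:complete}
N(C)\subseteq N(y)\qquad\text{for every } y\in Z\sm N[u].
\end{equation}
Indeed, suppose that $t\in N(C)\sm N(y)$. The path that goes from $u$ to $t$ and then through $C$ to $w$ misses $y$. By~\eqref{eq:w} we get $y\in A\cap Z$, and so $y$ is adjacent to $t$, a contradiction.

To prove (a), suppose that $p,q$ is a fork of $\{u\}$ in $H$. Then $p,q\notin N[u]$, so each of them lies in $C$ or in $Z$. If both lie in $C$, then $u,p,q$ is an asteroidal triple. So we may assume that $p\in Z$. By~\eqref{eq:complete}, the path from $u$ to $q$ that misses $p$ avoids $N(C)$, and therefore stays in $Z$. Thus $q\in Z$, and for the same reason the path from $u$ to $p$ stays in $Z$. This contradicts the admissibility of $u$ in $H[Z]$.

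To prove (b), let a clique $K$ separate two neighbors $y,z$ of $u$, and suppose that $A\not\subseteq K$. We have $u\in K$, so $K\subseteq N[u]$. Hence $C$ is contained in a component $C_0$ of $H\sm K$. We claim that some $a\in A$ lies outside $K\cup C_0$. This is clear if $A\cap C_0=\emptyset$. Otherwise, let $p$ be one of $y,z$ that is not in $C_0$. Then $w\in R_A(p)$, so $p\in A$ by~\eqref{eq:w}, and we take $a=p$.

Now $C\subseteq C_0\subseteq C(a)$, and the choice of $C$ gives $C=C_0$. It follows that $N(C)\subseteq K$ and $a\in Z$. The vertices $y$ and $z$ lie neither in $K$ nor, being neighbors of $u$, in $C$. So they lie in $Z$, and the clique $K\cap Z$ separates them in $H[Z]$. By induction $A\cap Z\subseteq K$, which contradicts $a\notin K$.
\end{proof}

We call a vertex $u\in A$ with properties (a) and (b) a \emph{tip} of $A$.

\section{Hamiltonicity and Toughness}

The goal of this section is the following characterization.

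\begin{THE}\label{the:tough}
Let $G$ be a nonempty AT-free graph.
\begin{enumerate}
\item If $G$ has at least three vertices, then $G$ is Hamiltonian if and only if it is $1$-tough.
\item $\ham(G)=\max\{\,c(G\sm X)-|X| : X\subseteq V(G)\,\}$.
\end{enumerate}
\end{THE}

For the induction we need a statement about paths with restricted ends.

\begin{DEF}
An \emph{instance} is a triple $(H,A,B)$, where $H$ is a nonempty AT-free graph, $A$ and $B$ are end sets of $H$, and
\begin{itemize}
\item[(I)] for every fork $p,q$ of $A\cup B$, every vertex of $A\cap B$ is adjacent to $p$ or to $q$.
\end{itemize}
A set $S\subseteq V(H)$ is \emph{critical} if $S\neq\emptyset$ and $\sigma(S)=1$. The instance is \emph{feasible} if
\begin{itemize}
\item[(F1)] $\sigma(X)\le 1-[A\subseteq X]-[B\subseteq X]$ for every $X\subseteq V(H)$, and
\item[(F2)] $A\cup B\not\subseteq S\cup D$ for every critical set $S$ and every component $D$ of $H\sm S$.
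\end{itemize}
A set $X$ is \emph{tight} if it satisfies (F1) with equality.
\end{DEF}

The definition is symmetric in $A$ and $B$. In a feasible instance, (F1) for $X=\emptyset$ shows that $H$ is connected and that $A$ and $B$ are nonempty. Every critical set is tight. Moreover,
\begin{equation}\label{eq:two}
\text{every vertex of a critical set $S$ has neighbors in at least two components of $H\sm S$,}
\end{equation}
since otherwise removing it from $S$ would give a set $X$ with $\sigma(X)\ge2$.

\begin{LEM}\label{lem:main}
If $(H,A,B)$ is a feasible instance, then $H$ has a Hamiltonian $A$--$B$ path.
\end{LEM}

We first derive the theorem from this lemma.

\begin{proof}[Proof of Theorem~\ref{the:tough}]
Hamiltonian graphs are $1$-tough. Conversely, let $G$ be $1$-tough with at least three vertices. By Lemma~\ref{lem:select} it has an admissible vertex $v$. Put $H=G\sm\{v\}$ and $A=B=N(v)$. By Proposition~\ref{pro:end} this is an instance, and (I) holds because $A\cup B$ has no fork. For every $X\subseteq V(H)$ we have $\sigma_H(X)=\sigma_G(X\cup\{v\})+1\le1$. If $N(v)\subseteq X$, then $X\neq\emptyset$ and $\sigma_H(X)=\sigma_G(X)-1\le-1$. This proves (F1). A set $S$ violating (F2) would have $\sigma_G(S)\ge1$. So Lemma~\ref{lem:main} gives a Hamiltonian path of $H$ with both ends in $N(v)$, and $v$ closes it to a Hamiltonian cycle.

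For the second part, let $k\geq1$ be the maximum in the statement. Deleting $X$ from a partition into $\ham(G)$ paths leaves at most $\ham(G)+|X|$ paths, so $k\le\ham(G)$. Let $H$ arise from $G$ by adding $k-1$ vertices, each adjacent to all other vertices of $H$, and put $A=B=V(H)$. This is an instance, and it clearly satisfies (F2). For $X=V(H)$ we have $\sigma_H(X)\le-1$. Every other set $X$ has $\sigma_H(X)\le1$: either it omits a new vertex and $H\sm X$ is connected, or $\sigma_H(X)=\sigma_G(X\cap V(G))-(k-1)$. So (F1) holds, and $H$ has a Hamiltonian path. Deleting the new vertices from it gives $\ham(G)\le k$.
\end{proof}

We prove Lemma~\ref{lem:main} with two operations on instances. The first adds edges and the second deletes a vertex.

\subsection{Adding Edges}

\begin{PRO}\label{pro:count}
Let $(H,A,B)$ be a feasible instance and let $P$ be a Hamiltonian $A$--$B$ path. No edge of $P$ lies inside a tight set. If $S$ is critical, then $S$ contains no end of $P$, and every component of $H\sm S$ is the vertex set of a subpath of $P$.
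\end{PRO}
\begin{proof}
Let $a\in A$ and $b\in B$ be the ends of $P$, and let $e(X)$ count the edges of $P$ inside $X$. Then
\[ c(H\sm X)\le c(P\sm X)=|X|+1-[a\in X]-[b\in X]-e(X). \]
If $X$ is tight, this forces $e(X)=0$ and $c(H\sm X)=c(P\sm X)$. If $X$ is critical, it also forces $a,b\notin X$.
\end{proof}

\begin{LEM}\label{lem:add}
Let $(H,A,B)$ be a feasible instance, and let $K$ be a minimal separator contained in a tight set $X$. Then $(H_K,A,B)$ is a feasible instance, and every Hamiltonian $A$--$B$ path of $H_K$ is a path of $H$.
\end{LEM}
\begin{proof}
By Lemma~\ref{lem:fill}, the triple is an instance. Adding edges does not increase $\sigma$, so (F1) is preserved. A set that is critical in $H_K$ is therefore critical in $H$ and leaves the same components in both graphs. So (F2) is preserved as well. Finally, $X$ is still tight in $H_K$ and contains all new edges, so Proposition~\ref{pro:count} applies.
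\end{proof}

\subsection{Deleting a Vertex}

Let $(H,A,B)$ be a feasible instance. A vertex $a\in A$ is \emph{blocked} by $(S,D)$ if $S$ is critical, $D$ is a component of $H\sm S$ containing $a$, and $B\subseteq S\cup D$. The vertex $a$ is \emph{safe} if it is not blocked and
\begin{equation}\label{eq:safe}
\sigma(X)\le-[B\subseteq X]\qquad\text{for every $X\subseteq V(H)$ with $a\in X$.}
\end{equation}
When a vertex is considered as a member of $B$, the roles of $A$ and $B$ are exchanged. If $|A|=1$, then the vertex of $A$ is safe by (F1) and (F2).

\begin{LEM}\label{lem:delete}
Let $(H,A,B)$ be a feasible instance with at least two vertices, and let $a\in A$ be admissible. Then $(H\sm\{a\},\,N(a),\,B\sm\{a\})$ is an instance. It is feasible if $a$ is safe.
\end{LEM}
\begin{proof}
Denote the new triple by $(H',A',B')$, and write $\sigma'$ for $\sigma_{H'}$. By Proposition~\ref{pro:end}, $A'$ and $B'$ are end sets. Suppose that $p,q$ is a fork of $A'\cup B'$ in $H'$, and that $v\in A'\cap B'$ is adjacent to neither $p$ nor $q$. The vertex $a$ is also adjacent to neither. If one of the two paths of the fork starts in $A'$, prefix it with $v,a$ to get a walk that starts in $B$. This shows that $p,q$ is a fork of $B$ in $H$, a contradiction. So (I) holds.

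Now let $a$ be safe and $X\subseteq V(H')$. By~\eqref{eq:safe},
\[ \sigma'(X)=\sigma(X\cup\{a\})+1\le1-[B'\subseteq X], \]
which is (F1) unless $A'\subseteq X$. If $A'\subseteq X$, then $X\ne\emptyset$ and $\{a\}$ is a component of $H\sm X$, so $\sigma'(X)=\sigma(X)-1\le0$. If in addition $B'\subseteq X$, then $X$ is not critical in $H$, because $(X,\{a\})$ would block $a$. In that case $\sigma'(X)\le-1$. This proves (F1).

Suppose that $S$ and $D$ violate (F2) in $H'$. We have $N(a)\subseteq S\cup D$, and $N(a)\not\subseteq S$ by (F1). So $S$ is critical in $H$ and $(S,D\cup\{a\})$ blocks $a$, a contradiction.
\end{proof}

A Hamiltonian $A'$--$B'$ path of $H'$, prefixed with $a$, is a Hamiltonian $A$--$B$ path of $H$. The next lemma describes how a tip can violate~\eqref{eq:safe}.

\begin{LEM}\label{lem:unsafe}
Let $(H,A,B)$ be a feasible instance with $|B|\ge2$, let $a$ be a tip of $A$, and let $X\ni a$ violate~\eqref{eq:safe}. Then $X$ is tight, and one of the following holds.
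\begin{enumerate}
\item[(i)] $X$ separates two neighbors of $a$, and no subset of $X$ that separates them is a clique.
\item[(ii)] $\sigma(X)=0$ and $a$ is blocked.
\end{enumerate}
\end{LEM}
\begin{proof}
We have $\sigma(X)\ge1-[B\subseteq X]$. By (F1), the set $X$ is tight and $A\not\subseteq X$. If $X$ separates two neighbors of $a$, then (i) follows from property (b) of a tip. Otherwise $S=X\sm\{a\}$ has $\sigma(S)\ge\sigma(X)+1$. By (F1) this forces $\sigma(S)=1$ and $\sigma(X)=0$, and hence $B\subseteq X$. As $|B|\ge2$, the set $S$ is nonempty. Thus $S$ and the component of $H\sm S$ containing $a$ block $a$.
\end{proof}

\subsection{The Induction}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Take a counterexample with as few vertices as possible and, subject to this, as many edges as possible. It has at least two vertices. By Lemma~\ref{lem:add},
\begin{equation}\label{eq:clique}
\text{every minimal separator contained in a tight set is a clique.}
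\end{equation}
Let $a$ be a tip of $A$ and let $b$ be a tip of $B$. By Lemma~\ref{lem:delete}, neither is safe. In particular $|A|,|B|\ge2$. By~\eqref{eq:clique}, case (i) of Lemma~\ref{lem:unsafe} cannot occur. Hence neither $a$ nor $b$ lies in a critical set, and both are blocked.

Choose $(S_1,D_1)$ blocking $a$ and $(S_2,D_2)$ blocking $b$, each with $D_i$ as large as possible. Thus
\[ B\subseteq S_1\cup D_1,\qquad A\subseteq S_2\cup D_2 . \]
Since $a\notin S_2$ and $b\notin S_1$, both $a$ and $b$ lie in $D_1\cap D_2$. Put $K_i=N(D_i)\subseteq S_i$. We reach a contradiction in five steps.

\smallskip\noindent\emph{Step 1: $K_i$ has a full component $C_i\ne D_i$, and hence is a clique.}
Let $C$ and $C'$ be components of $H\sm N[D_i]$. Their neighborhoods are subsets of $K_i$. Suppose that there are $s\in N(C)\sm N(C')$ and $s'\in N(C')\sm N(C)$. Take $p\in C$ and $q\in C'$. A path from $a$ to $p$ through $D_i$, $s$ and $C$ misses $q$, and a path from $a$ to $q$ through $D_i$, $s'$ and $C'$ misses $p$. This is impossible, as $a$ is admissible. So the neighborhoods of the components of $H\sm N[D_i]$ form a chain under inclusion. By~\eqref{eq:two} their union is $K_i$, so one of them equals $K_i$. Thus $K_i$ is a minimal separator, and it is a clique by~\eqref{eq:clique}.

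\smallskip\noindent\emph{Step 2: one of $D_1,D_2$ contains the other.}
Suppose not. The two sets are connected and intersect, so $D_1$ meets $K_2$ and $D_2$ meets $K_1$. Since $K_2$ is a clique, $K_2\subseteq N[D_1]$, and so $C_1$ avoids $K_2$. A vertex of $D_2\cap K_1$ has a neighbor in the connected set $C_1$, and therefore $C_1\subseteq D_2$. In the same way $C_2\subseteq D_1$. Take $p\in C_1$ and $q\in C_2$. A path from $a$ to $p$ inside $D_2$ misses $q$, and a path from $a$ to $q$ inside $D_1$ misses $p$. Again this contradicts the admissibility of $a$.

By symmetry, we assume from now on that $D_1\subseteq D_2$.

\smallskip\noindent\emph{Step 3: $D_2\subseteq B$.}
By (F2) for $(S_2,D_2)$, there is a vertex $b^*\in B\sm(S_2\cup D_2)$. It lies in $S_1$ and outside $N[D_2]$. By~\eqref{eq:two} it has two neighbors in different components of $H\sm S_1$. Neither neighbor lies in $D_2$, so neither lies in $D_1$, and hence neither lies in $B$. They are nonadjacent, so one of them, say $z$, is not in the clique $K_2$. Thus $z\notin N[D_2]$.

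Suppose that $y\in D_2\sm B$. The path $b^*z$ misses $y$, and a path from $b$ to $y$ inside $D_2$ misses $z$. So $y,z$ is a fork of $B$, a contradiction.

\smallskip\noindent\emph{Step 4: $D_1=D_2$.}
By Step~3 we have $D_2\subseteq S_1\cup D_1$. Suppose that $s\in D_2\sm D_1$. Then $s\in S_1$, and all neighbors of $s$ lie in $S_1\cup D_1\cup K_2$. The clique $K_2$ meets at most one component of $H\sm S_1$. By~\eqref{eq:two}, $s$ therefore has neighbors in exactly two components, one of which is $D_1$. The set $S_1\sm\{s\}$ is nonempty, since it contains $b^*$, and so it is critical. Together with the component that contains $D_1\cup\{s\}$, it blocks $a$. This contradicts the choice of $D_1$.

\smallskip\noindent\emph{Step 5: the contradiction.}
Let $D=D_1=D_2$, let $H^*=H\sm N[D]$, and let $U=(A\cup B)\cap V(H^*)$. The set $U$ contains $b^*$. By Step~3 the vertex $a$ lies in $A\cap B$, and it has no neighbor in $H^*$. A fork of $U$ in $H^*$ would be a fork of $A\cup B$ in $H$ violating (I). So $U$ is an end set of $H^*$. Let $u$ be a tip of $U$ in $H^*$.

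Since $u\in(A\cup B)\sm D$, we have $u\in S_i$ for some $i\in\{1,2\}$. By~\eqref{eq:two}, $u$ has neighbors $y,z$ in different components of $H\sm S_i$. Neither lies in $D$, because $u\notin N[D]$. As $N(D)\subseteq S_i$, both lie in $H^*$. By~\eqref{eq:clique}, some clique $K\subseteq S_i$ separates $y$ and $z$ in $H$. The clique $K\cap V(H^*)$ separates them in $H^*$, so $U\subseteq K$ by property (b) of a tip. Therefore
\[ A\cup B\subseteq U\cup N[D]\subseteq S_i\cup D, \]
which contradicts (F2).
\end{proof}

\section{Algorithms on AT-Free Graphs}\label{sec:alg}

We now turn the characterization into algorithms.

\begin{THE}\label{the:alg}
\textsc{Partitioning Into Paths}, \textsc{Hamiltonian Path} and \textsc{Hamiltonian Cycle} are solvable in polynomial time on AT-free graphs. A minimum partition into paths, and a Hamiltonian cycle if one exists, can also be constructed in polynomial time.
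\end{THE}

The proof of Theorem~\ref{the:tough} shows how to express these problems by instances. For a cycle in a graph with at least three vertices, use $(G\sm\{v\},N(v),N(v))$ with $v$ admissible. For a partition into at most $k$ paths, add $k-1$ vertices adjacent to all others and let $A=B$ be the whole vertex set. It therefore suffices to decide whether an instance has a Hamiltonian $A$--$B$ path, and to find one. Lemmas~\ref{lem:lp} and~\ref{lem:construct} do this.

\subsection{The Linear Program}

The system $\LP(H,A,B)$ has nonnegative real variables $x_e$ for $e\in E(H)$, $y_v$ for $v\in A$, and $z_v$ for $v\in B$. For $W\subseteq V(H)$, let $d(W)$ be the sum of $x_e$ over the edges with exactly one end in $W$, and let
\[ m(W)=\sum_{v\in W\cap A}y_v+\sum_{v\in W\cap B}z_v . \]
The constraints are:
\begin{center}
\begin{tabular}{lll}
(L1) & $\sum_{v\in A}y_v=\sum_{v\in B}z_v=1$ & (ends)\\[2pt]
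(L2) & $d(\{v\})+m(\{v\})=2$ for every vertex $v$ & (degrees)\\[2pt]
(L3) & $d(W)+m(W)\ge2$ for every nonempty $W\subseteq V(H)$ & (connectivity)
\end{tabular}
\end{center}
This system resembles the integer program of~\cite{GLO13}. It is the path form of the subtour relaxation of Dantzig, Fulkerson and Johnson~\cite{DFJ54}. That the relaxation implies toughness conditions goes back to Chv\'atal~\cite{Chv73b}.

\begin{LEM}\label{lem:lp}
For an instance $(H,A,B)$, the following are equivalent and can be tested in polynomial time:
\begin{enumerate}
\item $H$ has a Hamiltonian $A$--$B$ path;
\item $\LP(H,A,B)$ has a solution;
\item the instance is feasible.
\end{enumerate}
\end{LEM}
\begin{proof}
The edges and the two ends of a Hamiltonian $A$--$B$ path give a $0/1$ solution, so 1 implies 2. By Lemma~\ref{lem:main}, 3 implies 1.Suppose that the system has a solution, and let $X\subseteq V(H)$. We sum (L3) over the components of $H\sm X$ and then use (L1) and (L2):
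\[ 2\,c(H\sm X)\ \le\ d(X)+2-m(X)\ \le\ 2|X|+2-2m(X). \]
Since $m(X)\ge[A\subseteq X]+[B\subseteq X]$, this gives (F1). If $X$ is critical, then $m(X)=0$ and (L3) holds with equality for every component of $H\sm X$. If also $A\cup B\subseteq X\cup D$ for a component $D$, then $m(D)=2$ and $d(D)=0$. But then $V(H)\sm D$ violates (L3). This gives (F2), so 2 implies 3.

To check (L3) for a given point, give each edge $e$ capacity $x_e$, and add a root joined to each vertex $v$ with capacity $m(\{v\})$. Then (L3) says that every cut has capacity at least $2$. A minimum cut computation checks this, so Proposition~\ref{pro:lp} applies.
\end{proof}

\subsection{Constructing the Path}

By Lemma~\ref{lem:lp} we can compute $\ham$ for AT-free graphs. This lets us find tight sets.

\begin{PRO}\label{pro:find}
Given an AT-free graph $H$ and $Y\subseteq V(H)$, a set $X\supseteq Y$ that maximizes $\sigma(X)$ can be found in polynomial time.
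\end{PRO}
\begin{proof}
By Theorem~\ref{the:tough} the maximum is $\ham(H\sm Y)-|Y|$, where $\ham$ of the empty graph is $0$. Add vertices to $Y$, one at a time, as long as this value does not decrease. When no vertex can be added, $Y$ itself attains the maximum.
\end{proof}

\begin{LEM}\label{lem:construct}
Given a feasible instance $(H,A,B)$, a Hamiltonian $A$--$B$ path can be found in polynomial time.
\end{LEM}
\begin{proof}
Assume that $H$ has at least two vertices, and compute tips $a$ of $A$ and $b$ of $B$. We first arrange that one of them is safe. This already holds if $|A|=1$ or $|B|=1$.

Otherwise, use Proposition~\ref{pro:find} to look for a set $X$ violating~\eqref{eq:safe}. Try $Y=\{a\}$ first, which finds a critical set containing $a$ if there is one, and then try $Y=B\cup\{a\}$. Suppose that a set is found and that it falls under case (i) of Lemma~\ref{lem:unsafe}. Shrink it to a minimal separator $K$ of the two neighbors of $a$, replace $H$ by $H_K$, and start again with new tips. Treat $b$ in the same way. Every restart adds an edge, so there are fewer than $|V(H)|^2$ restarts. By Lemma~\ref{lem:add}, they preserve feasibility and do not change the set of Hamiltonian $A$--$B$ paths.

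When no restart applies, Lemma~\ref{lem:unsafe} shows that neither tip lies in a critical set, and that each tip is safe or blocked. Suppose that $a$ is blocked by $(S_1,D_1)$ and $b$ by $(S_2,D_2)$. As before, $a\in D_1\cap D_2$. Since $a$ is admissible and lies in no critical set, $(H,\{a\},V(H))$ is a feasible instance. So $H$ has a Hamiltonian path starting at $a$. By Proposition~\ref{pro:count}, $D_1$ and $D_2$ are initial segments of this path, say with $D_1\subseteq D_2$. Now take a Hamiltonian $A$--$B$ path, which exists by Lemma~\ref{lem:main}. By Proposition~\ref{pro:count}, its ends avoid $S_1\cup S_2$, so both lie in $D_2$, and $D_2$ is the vertex set of a subpath. Hence $D_2=V(H)$, which is impossible as $S_2\neq\emptyset$.

So one of the tips is safe, and one of the two smaller instances given by Lemma~\ref{lem:delete} is feasible. We find a feasible one with Lemma~\ref{lem:lp}, solve it recursively, and attach the deleted tip. There is a single recursive call, so the running time is polynomial.
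\end{proof}

This completes the proof of Theorem~\ref{the:alg}.

\subsection{Beyond AT-Free Graphs}

Let $\mu(G)$ be the largest order of a quotient graph in the modular decomposition of $G$ that contains an asteroidal triple, or $0$ if there is none. Complete and edgeless graphs are AT-free, so $\mu(G)$ is at most the modular-width. Quotient graphs are isomorphic to induced subgraphs, so $\mu(G)=0$ for AT-free graphs, whose modular-width is unbounded.

\begin{THE}\label{the:mw}
\textsc{Partitioning Into Paths}, \textsc{Hamiltonian Path} and \textsc{Hamiltonian Cycle} are fixed-parameter tractable with parameter $\mu$.
\end{THE}
\begin{proof}
As in~\cite{GLO13}, we compute records from the leaves of the modular decomposition to its root. Consider a node $H=Q(G_1,\dots,G_k)$ whose children have records $(p_i,n_i)$. If $Q$ has an asteroidal triple, then $k\le\mu(G)$ and we apply Proposition~\ref{pro:glo}.

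Otherwise, let $G_i'$ consist of a clique on $n_i-p_i+1$ vertices and $p_i-1$ isolated vertices, and put $H'=Q(G_1',\dots,G_k')$. Each $G_i'$ has record $(p_i,n_i)$. By Proposition~\ref{pro:glo}, $H'$ has the same record as $H$ and is Hamiltonian exactly when $H$ is. By Theorem~\ref{the:alg}, it remains to show that $H'$ is AT-free.

Suppose that $x,y,z$ is an asteroidal triple of $H'$. A path that misses a vertex of $G_i'$ cannot enter or leave $G_i'$. If $x$ and $y$ lie in the same $G_i'$, then the path from $x$ to $z$ that misses $y$ stays in $G_i'$. This is impossible, because $G_i'$ is a disjoint union of cliques and $x,z$ are nonadjacent. So $x,y,z$ lie in three different parts, and each of the three paths avoids the part of the vertex it misses. Projecting the paths to $Q$ gives an asteroidal triple of $Q$, a contradiction.
\end{proof}

\section{Conclusion}

We have shown that Hamiltonicity, fractional Hamiltonicity and $1$-toughness coincide on AT-free graphs with at least three vertices, and that cycles and optimal path partitions can be found in polynomial time. The characterization by toughness cannot tolerate even one asteroidal triple. Take a triangle, attach a pendant vertex to each of its vertices, and add a vertex adjacent to all six. This well-known graph is $1$-tough and not Hamiltonian, and it has exactly one asteroidal triple.

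Our algorithms use linear programming, and we have not tried to optimize their running times. A combinatorial algorithm would need a direct way of finding tight sets.

Two further problems are not settled by our method. The first is \textsc{Longest Path} on AT-free graphs, which by Theorem~\ref{the:tough} asks for a largest induced subgraph in which $\sigma(X)\le1$ for every $X$. The second is \textsc{Hamiltonian Path} with two arbitrary prescribed ends. Lemmas~\ref{lem:lp} and~\ref{lem:construct} solve it when the two ends are admissible, but other ends lead to obstructions that (F1) and (F2) do not capture.

\end{document}
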